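# Delayed Insertion Sort: Adaptive Sorting Without the Linear Term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a sorting algorithm, called *delayed InsertionSort*, whose number of comparisons on partially sorted data matches the information-theoretic lower bound up to a sublinear term. The best bounds for natural merge sorts, like Fredman's general bound of 1976, exceed that lower bound by a term linear in the length $n$ of the array.

We prove that this term disappears once we give up prior knowledge of the order inside blocks of $K$ consecutive ranks. For every distribution $\mu$ on permutations, our algorithm sorts each permutation $\pi$ with $\log_2(1/\mu_K(\pi))+O(nK^{-c})$ comparisons. Here $\mu_K$ is obtained from $\mu$ by shuffling each block, and $c>0$ is an absolute constant.

Then, we show that this shuffling is almost free in the classical settings. An array with $o(n)$ runs, all of length $o(n)$, and with run-length entropy $\mathcal H$ is sorted with $n\mathcal H+o(n)$ comparisons, run detection included. Every partial order $\mathcal P$ of height $o(n)$, with $e(\mathcal P)$ linear extensions, is sorted with $\log_2 e(\mathcal P)+o(n)$ comparisons. These bounds are deterministic and hold in the worst case.

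## 1 Introduction

Telling $M$ orderings apart takes at least $\log M$ comparisons, where $\log$ is the binary logarithm. Adaptive sorting aims at meeting this bound on inputs that have some structure. The most widely used structure is the *run decomposition*, obtained by cutting the array greedily, from left to right, into non-decreasing or decreasing pieces. If these runs have lengths $r_1,\dots,r_\rho$, their entropy is $\mathcal H=\sum_i (r_i/n)\log(n/r_i)$, and about $n\mathcal H$ comparisons are needed [2].

**Context and related work.** TimSort has merge cost up to $\frac32 n\mathcal H+O(n)$ [1, 3]. Munro and Wild's PowerSort [12] has merge cost at most $n(\mathcal H+2)$. Jugé [9], whose article is our starting point, obtains $n(\mathcal H+2.48)$ with adaptive ShiversSort, a small modification of TimSort, and $n(\mathcal H+2)$ with a variant. He also shows that no stable merge policy improves that constant $2$ on all inputs. Detecting the runs takes $n-1$ more comparisons, and the resulting bound $n\mathcal H+3n$ is also that of recent algorithms [8]. Thus, the leading term is understood, and the question is whether the linear term belongs to the problem or to the algorithms.

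The same question arises far beyond runs. Fredman [7] proved that a permutation from any known set $\Gamma$ can be sorted with $\log|\Gamma|+2n$ comparisons. Moran and Yehudayoff [11] extended this bound to $\log(1/\mu(\pi))+2n$ for a distribution $\mu$. For the linear extensions of a partial order, one can achieve $O(\log e(\mathcal P))$ [10], or $(1+\delta)\log e(\mathcal P)+O_\delta(n)$ in polynomial time [4]. Neither improves on Fredman's bound when $\log e(\mathcal P)$ is superlinear. Sorting with few inversions is also understood up to a linear term [5].

To our knowledge, the linear term has been removed in none of these general settings. It has been removed when nothing is known about the input: Sergeev [14], improving on Ford and Johnson [6], sorts with $\log n!+o(n)$ comparisons.

| Input | Previous bound | This article |
|---|---|---|
| $o(n)$ unknown runs of length $o(n)$ | $n\mathcal H+3n$ | $n\mathcal H+o(n)$ |
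| Partial order of height $o(n)$ | $\log e(\mathcal P)+2n$ | $\log e(\mathcal P)+o(n)$ |
| At most $k$ inversions, $k/n\to\infty$ | counting bound $+\,O(n)$ | counting bound $+\,o(n)$ |
| Any distribution $\mu$ | $\log(1/\mu(\pi))+2n$ | $\log(1/\mu_K(\pi))+O(nK^{-c})$ |

*Table 1: Upper bounds on the number of comparisons.*

**Contributions.** Our algorithms are deterministic comparison trees. Equal keys are ordered by position, so that sorting is stable and each array $A$ defines a permutation $\pi$, where $\pi(t)$ is the rank of $A[t]$. The constant $c>0$ and all hidden constants are absolute.

Two permutations $\pi$ and $\sigma$ belong to the same *$K$-class* if $\lceil\pi(t)/K\rceil=\lceil\sigma(t)/K\rceil$ for all $t$. We denote by $\mu_K(\pi)$ the average of $\mu$ over the $K$-class of $\pi$.

**Theorem 1.** *Let $1\le K\le n$, and let $\mu$ be any probability distribution on permutations of length $n$. There is an algorithm that sorts all arrays of length $n$ and performs, on every permutation $\pi$, at most $\log(1/\mu_K(\pi))+O(nK^{-c})$ comparisons.*

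The cost function of every sorting algorithm satisfies Kraft's inequality. Theorem 1 is a converse: every function that satisfies this inequality and is constant on $K$-classes can be achieved, up to $O(nK^{-c})$.

For runs, this yields one algorithm that is optimal for all run lengths at once. Let $\mathcal N(A)$ be the number of permutations with the same multiset of run lengths as $A$. Even an algorithm designed for that multiset needs $\log\mathcal N(A)$ comparisons in the worst case.

**Theorem 2.** *There is an algorithm that, given no information about the runs, sorts every array $A$ with at most $\log\mathcal N(A)+O(n^{1-c}r^c)$ comparisons, where $r$ is the length of the longest run. Moreover, $\log\mathcal N(A)=n\mathcal H+O(\rho\log(2n/\rho))$.*

**Theorem 3.** *Every partial order $\mathcal P$ on $n$ elements whose longest chain has $h$ elements can be sorted with at most $\log e(\mathcal P)+O(n^{1-c}h^c)$ comparisons.*

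These results concern comparisons only. We do not claim an efficient implementation, and our exponent $c$ is very small.

Our algorithm combines Fredman's insertion guided by weights with the idea, found in Sergeev's work, of inserting many elements together. Section 2 describes it and reduces Theorem 1 to a search problem. Section 3 derives the applications, and Section 4 solves the search problem.

## 2 Delayed InsertionSort

Consider unknown integers. A *query* either asks whether an unknown is at most a given threshold, or compares two unknowns $x$ and $y$. In the latter case, the answer is a true inequality, $x\le y$ or $y\le x$. An *integer interval* is a closed interval with integer endpoints, and $|I|$ is the length of $I$.

Binary search may waste almost one query per unknown, because of rounding. The following result, proved in Section 4, avoids this waste.

**Theorem 4.** *There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $N\ge2$. Any number of unknown integers, lying in given integer intervals $I_i\subseteq[0,N]$ of positive length, can be determined with at most*
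$$\sum_i\big(\log|I_i|+O(|I_i|^{-\varepsilon})\big)+O(N^8)$$
*queries.*

### 2.1 Description of the algorithm

Let $N$ be the least power of two with $N\ge\max\{2,K^{1/23}\}$, and set
$$P=N^9,\qquad L=N^{20},\qquad D=N^{21}.$$
The *code* of $\pi$ is the vector $z(\pi)$ defined by $z_t(\pi)=|\{u<t:\pi(u)<\pi(t)\}|$. We first turn $\mu$ into a slowly varying density on codes. This is possible because the codes of a $K$-class fill a box.

**Lemma 5.** *There is a positive probability density $f$ on $\mathbb R^n$ such that $f(y')\ge f(y)\,e^{-\|y-y'\|_1/D}$ for all $y,y'$, and $f(z(\pi))\ge\mu_K(\pi)\,2^{-O(n/N)}$ for all $\pi$.*

*Proof.* A $K$-class $\Omega$ assigns a block of ranks to each position. Let $a_t$ count the positions $u<t$ in lower blocks than $t$, and let $j_t$ count the positions $u\le t$ in the same block as $t$. Then $|\Omega|=\prod_t j_t$, and every $\pi\in\Omega$ satisfies $z_t(\pi)\in B_t=[a_t,a_t+j_t-1]$. Set
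$$f(y)=\sum_\Omega\mu(\Omega)\prod_{t=1}^n\frac{\exp(-\operatorname{dist}(y_t,B_t)/D)}{j_t-1+2D},$$
where $B_t$ and $j_t$ depend on $\Omega$. Each factor has integral $1$, and the first inequality is immediate.

Keeping only the class of $\pi$ gives $f(z(\pi))\ge\mu_K(\pi)\prod_t(1+2D/j_t)^{-1}$. Finally, $D\sum_t1/j_t\le D\lceil n/K\rceil(1+\ln K)=O(n/N)$. ∎

The algorithm maintains a sorted list and a set of *pending* elements. The *gaps* of the list are the places where an element may be inserted. Each pending element has a *range*, which is a set of consecutive gaps known to contain it. When an insertion splits a gap, every range that contained this gap receives both parts. A pending element is *swollen* if its range has gained more than $L/N$ gaps in this way.

The *load* of a gap $g$ is the number of ranges that contain it. Its *estimate* $\mathsf{est}(g)$ is the number of list elements below $g$, plus the number of ranges lying entirely below $g$. Estimates increase strictly from left to right. Hence, one comparison at most decides whether the gap of a new element has an estimate above a given threshold.

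> **Algorithm 1: delayed InsertionSort**
>
> For $t=1,\dots,n$, perform steps 1 to 3.
>
> 1. Let $g$ be the unknown gap of $A[t]$. Let $f_t(y)$ be the integral of $f$ over $I_1\times\dots\times I_{t-1}\times\{y\}\times\mathbb R^{n-t}$, and set $I_t=\mathbb R$. While $|I_t|>L$, cut $I_t$ into two closed intervals of equal $f_t$-mass, and use at most one comparison to keep one that contains $\mathsf{est}(g)$.
> 2. Make $A[t]$ pending. Its range consists of the gaps whose estimate lies in $I_t$.
> 3. If some gap has load $P$, *flush* the $P$ elements whose range contains it. Insert the non-swollen ones together, as explained below. Then insert each swollen one by binary search in its range.
>
> Finally, insert each remaining element by binary search in its range.

In a flush, the non-swollen ranges share a gap and have at most $2L$ gaps each. Thus they lie within $4L$ consecutive gaps, which we cut into at most $8N$ groups of $N^{19}-P$ gaps, the last group being possibly shorter. The index of an element's group is an unknown integer in a known interval, which we enlarge to length $\lceil N/4\rceil$ if it is shorter.

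Every query on these integers costs at most one comparison, so we determine them by Theorem 4, with parameter $9N$. We then insert each element by binary search in its group. This costs at most $19\log N$ comparisons, since no group grows beyond $N^{19}$ gaps.

### 2.2 Worst-case analysis

**Lemma 6.** *The following statements hold.*

1. *Loads never exceed $P$, and they are less than $P$ during step 1.*
2. *Step 1 ends with $L/4\le|I_t|\le L$, and $z_t(\pi)$ is within distance $P$ of $I_t$.*
3. *The range created in step 2 has at most $|I_t|+1$ gaps. It has at least $L/(8P)$ gaps, unless it contains the first or the last gap.*

*Proof.* Only step 2 increases loads. If a load reaches $P$, then $A[t]$ is among the flushed elements, which restores the first claim.

The function $f_t$ is positive, and $\ln f_t$ is $1/D$-Lipschitz. The interval $I_t$ always contains $\mathsf{est}(g)$ while its mass is repeatedly halved, so the loop ends. Suppose that the last cut, at a point $m$, leaves a length $\ell\le L/2$. The discarded part has length at least $L/2$ and the same mass. Hence
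$$\ell f_t(m)\,e^{L/(2D)}\ge (L/2)f_t(m)\,e^{-L/(2D)},$$
and $\ell\ge L/4$. Moreover, $0\le z_t(\pi)-\mathsf{est}(g)<P$, because this difference only counts elements whose range contains $g$.

The third claim follows, since the estimates of adjacent gaps differ by at least $1$ and at most $P$. ∎

*Proof of Theorem 1.* Ranges are always correct, so the algorithm sorts every array. Let $q$ be the total number of cuts made in step 1. By Lemmas 5 and 6,
$$2^{-q}=\int_{I_1\times\dots\times I_n}f\ \ge\ f(z(\pi))\,e^{-n(L+P)/D}\prod_t|I_t|.$$
Therefore $q+\sum_t\log|I_t|\le\log(1/\mu_K(\pi))+O(n/N)$. It remains to prove that the insertions cost at most $\sum_t\log|I_t|+O(nN^{-\varepsilon})$.

If $A[t]$ is flushed while not swollen, its interval of group indices has length between $N/4$ and $(1+O(1/N))|I_t|/N^{19}$. Its insertion thus costs at most $\log|I_t|+O(N^{-\varepsilon})$. There are at most $n/P$ flushes, so the terms $O(N^8)$ of Theorem 4 add up to $O(n/N)$.

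Let $d_t$ be the number of gaps gained by the range of $A[t]$ before its insertion. Each insertion enlarges at most $P$ ranges, so $\sum_td_t\le nP$. In particular, at most $nPN/L$ elements become swollen. By Lemma 6, at most $2P+8(n+1)P^2/L$ elements remain after the main loop. Both numbers are $O(n/N)$. Each of these elements costs at most
$$\lceil\log(|I_t|+1+d_t)\rceil\le\log|I_t|+O(1+d_t/L),$$
and these excesses add up to $O(n/N)$. This proves the theorem with the exponent $c_0=\varepsilon/23$. ∎

## 3 Partial orders, runs and inversions

For a non-empty set $\Gamma$ of permutations, let $\Gamma^K$ be the union of the $K$-classes that meet $\Gamma$. Applied to the uniform distribution on $\Gamma^K$, Theorem 1 sorts every member of $\Gamma$ with $\log|\Gamma^K|+O(nK^{-c_0})$ comparisons. We now bound $|\Gamma^K|$ in several settings. All our statements hold with $c=c_0/4$.

The first bound uses the classical relation between linear extensions and volumes [15].

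**Lemma 7.** *If $\Gamma$ is the set of linear extensions of a partial order $\mathcal P$ of height at most $h$, then $|\Gamma^K|\le|\Gamma|\,e^{Kh}(eK)^{\lceil n/K\rceil}$.*

*Proof.* Represent the $b$th block of ranks, of size $k_b$, by the open interval from $(b-1)K$ to $(b-1)K+k_b$. Represent a $K$-class $\Omega$ by the box of those $u\in\mathbb R^n$ for which each $u_t$ lies in the interval of the block of $t$. These boxes are disjoint. Since $k!\le ek\,(k/e)^k$, each has volume
$$\prod_bk_b^{k_b}\ge|\Omega|\,e^n(eK)^{-\lceil n/K\rceil}.$$

If $\Omega$ meets $\Gamma$ and $s<_{\mathcal P}t$, then $u_s<u_t+K$ throughout its box. Add $K\ell_t$ to each coordinate $u_t$, where $\ell_t\le h$ is the size of the longest chain ending at $t$. This translation sends all such boxes into the set of order-preserving points of $[0,n+Kh]^n$. That set has volume $|\Gamma|(n+Kh)^n/n!\le|\Gamma|e^{n+Kh}$. ∎

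*Proof of Theorem 3.* By Lemma 7, the cost is at most $\log e(\mathcal P)+O(Kh+nK^{-c_0})$. Choose $K=\lceil\sqrt{n/h}\,\rceil$. ∎

*Proof of Theorem 2.* Group the permutations into families according to their multiset of run lengths. Since $n$ has $2^{O(\sqrt n)}$ integer partitions, there are $2^{O(\sqrt n)}$ families.

If the longest run has length $r$, every monotonic subarray has length at most $r+1$. Indeed, all its entries, except possibly the first, belong to one run. Now, the runs are determined by the $n-1$ comparisons between neighbours. Thus, a family $\mathcal F$ is a disjoint union of sets of linear extensions of partial orders of height at most $r+1$. Summing the bound of Lemma 7 over these sets gives
$$\log|\mathcal F^K|\le\log|\mathcal F|+O(Kr+nK^{-c_0}).$$
Let $\mu$ be the average, over all families, of the uniform distributions on $\mathcal F^K$. Then $\mu_K=\mu$, and Theorem 1 sorts every array $A$ with at most
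$$\log\mathcal N(A)+O(\sqrt n+Kr+nK^{-c_0})\tag{1}$$
comparisons.

We choose $K$ by a preliminary probe, in rounds $s=1,2,4,\dots$. Round $s$ examines the $s$ subarrays of length $\lfloor n/s^2\rfloor$ that start at the positions $1+i\lfloor n/s\rfloor$, for $0\le i<s$. Each is scanned until its first change of direction. We stop after the first round that finds a monotonic subarray, counting those of length at most $2$ as monotonic. Round $s$ costs at most $\min\{s(r+1),n/s\}$, so the probe costs $O(\sqrt{nr})$.

The last value of $s$ satisfies $s\ge\sqrt{n/(r+2)}$. It also satisfies $r=O(n/s)$, because no run contains a subarray of the preceding round. With $K=\lceil\sqrt s\,\rceil$, the error in (1) is therefore $O(n(r/n)^{c_0/4})$.

Finally, we estimate $\mathcal N(A)$. Let $M=n!/\prod_ir_i!$. The usual bounds on factorials give $n\mathcal H-\rho\log(en/\rho)\le\log M\le n\mathcal H$. Choosing the boundaries, directions and contents of the runs shows that $\mathcal N(A)\le\binom{n-1}{\rho-1}2^\rho M$.

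Conversely, all runs but the last have length at least $2$. Place the $\rho-1$ largest values at the ends of the first $\rho-1$ runs, and the $\rho-1$ smallest values at the beginnings of the last $\rho-1$ runs. Distribute the other values freely, keeping each run increasing. This produces at least $M\binom n{\rho-1}^{-2}$ permutations with the required run lengths. ∎

**Corollary 8.** *Let $n\le k\le\binom n2$. The set $\Gamma_k$ of permutations with at most $k$ inversions can be sorted with $\log|\Gamma_k|+O(n(n/k)^c)$ comparisons.*

*Proof.* Inversion tables identify $\Gamma_k$ with the integer points of $\{y:0\le y_t<t,\ \sum_ty_t\le k\}$. Let $v(k)$ be the volume of this set. Rounding down shows that $v(k)\le|\Gamma_k|\le v(k+n)$, and scaling shows that $v(\alpha k)\le\alpha^nv(k)$ for $\alpha\ge1$. Since $\Gamma_k^K\subseteq\Gamma_{k+nK}$, we get $|\Gamma_k^K|\le(1+2nK/k)^n|\Gamma_k|$. Choose $K=\lceil\sqrt{k/n}\,\rceil$. ∎

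Some dependence on $r$ and $h$ is necessary. A sorted array needs $n-1$ comparisons, although $\mathcal N(A)=2$. Similarly, for $3h\le n$, stack $h-1$ antichains of size $3$ below an antichain of the remaining elements. An adversary can answer independently on each level and force three comparisons per triple. The excess over $\log e(\mathcal P)$ is then at least $(h-1)\log(4/3)$. Hence, the worst excess among partial orders of height at most $h$ is $o(n)$ if and only if $h=o(n)$.

## 4 Searching in batches

This section proves Theorem 4, and its notation is independent of Sections 2 and 3. Section 4.1 gives an algorithm that stores unfinished searches and prices them according to their number. If some interval became too expensive, then so would most intervals in a part of it (Sections 4.2 and 4.3). Comparing two of those would produce an expensive interval on which binary search wastes almost nothing, which is impossible (Section 4.4).

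### 4.1 Types and prices

The argument below is a form of the duality between amortised cost and complexity measures, as in [13]. Its quadratic potential comes from queueing theory [16].

For an interval $I$, set $T_0(I)=I$ and
$$T_{j+1}(I)=\{(x,y)\in T_j(I)^2:y_1\le x_1\}.$$
Thus $T_j(I)$ describes $2^j$ unknowns of $I$ ordered as a binomial tree, whose root $x_1$ is the largest. The *types* are the sets $T_j(I)$ and their analogues with reversed inequalities, for integer intervals $I\subseteq[0,N]$ and $2^j\le N$. An *item* is a tuple of unknowns together with a type known to contain it. The types $T_0([a,a])$ are *solved*.

A *price list* assigns a price $p(\tau)\ge0$ to each type, and the price $0$ to solved types. A *protocol* for a set $C\subseteq[0,N]^d$ is a finite query tree that, on every integer point of $C$, ends by partitioning the $d$ unknowns into items. Its cost is the worst-case sum of the number of queries and the prices of these items. Let $V(C)$ be the least cost of a protocol, and let $W(C)=2^{V(C)}$. If $C$ has no integer point, set $W(C)=0$.

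The function $W$ is monotonic, and $W(C\times C')\le W(C)W(C')$. For every query, one of the two answers leaves a set of value at least $W(C)/2$. Binary search shows that $W(I)\le2^g$ whenever $g\ge0$ is an integer and $|I|<2^g$.

**Lemma 9.** *If $W(C)>0$ and $x$ is a coordinate, there is an integer $m$ such that both $C\cap\{x\le m\}$ and $C\cap\{x\ge m\}$ have value at least $W(C)/2$.*

*Proof.* Take the least $m$ for which the first set has this property, and consider the query "$x\le m-1$?". ∎

By repetition, if $k$ is a power of two, we can cut $C$ along a coordinate into $k$ consecutive closed slices, each of value at least $W(C)/k$. We call this *splitting $C$ into $k$ parts*. The volumes of the parts add up to that of $C$.

A price list is *stable* if $p(\tau)+p(\tau')\le V(\tau\times\tau')+1/N$ for all types $\tau,\tau'$. Since $V(\tau)\le p(\tau)$, stability implies
$$W(\tau)W(\tau')\le2^{1/N}W(\tau\times\tau')\qquad\text{and}\qquad p(\tau)\le V(\tau)+1/N.\tag{2}$$

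**Proposition 10.** *There is an absolute constant $\varepsilon\in(0,1)$ such that, for every stable price list and every integer interval $I$ of positive length, $W(I)\le|I|+\varepsilon^{-1}|I|^{1-\varepsilon}$.*

*Proof of Theorem 4, assuming Proposition 10.* We keep a stock of items, from which solved items are discarded. Let $n_\tau$ be the number of items of type $\tau$, and set
$$M=18N^3,\qquad p(\tau)=n_\tau/M,\qquad\Psi=\sum_\tau n_\tau^2/(2M).$$
We add the unknowns to the stock one at a time. After each addition, and as long as some pair $(\tau,\tau')$ violates stability, we take two items of these types, run an optimal protocol for $\tau\times\tau'$, and store its output. A missing item is replaced by dummy unknowns whose values we fix ourselves. Queries involving dummies cost at most one true query. The missing items have total price at most $1/M$.

Such a move changes the vector $(n_\tau)$ by at most $4N$ in Euclidean norm. If it uses $q$ queries, then
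$$\Delta\Psi\le\big(V(\tau\times\tau')-q\big)-p(\tau)-p(\tau')+\frac{1+8N^2}{M}\le-q-\frac1{2N}.$$
Since $\Psi\ge0$, stability is eventually restored, and the potential pays for all queries.

Adding an unknown with interval $I$ to a stable stock increases $\Psi$ by $p(I)+1/(2M)$. By (2) and Proposition 10, this is at most $\log|I|+O(|I|^{-\varepsilon})$.

At the end, (2) and binary search give $p(\tau)=O(N\log N)$, so that $n_\tau=O(N^4\log N)$. There are $O(N^2\log N)$ types. Solving every remaining item by binary search thus costs $O(N^8)$. ∎

### 4.2 An extremal interval

From now on, we assume that a stable price list violates Proposition 10 for a small $\varepsilon$. Choose an integer interval $H_0$ of positive length that maximises $(W(I)-|I|)/|I|^{1-\varepsilon}$. Write $L=|H_0|$ and $W(H_0)=(1+\lambda)L$. Then
$$0<\lambda\le1,\qquad\varepsilon\lambda L^\varepsilon>1,\qquad1/N\le1/L\le\varepsilon^2\lambda^2.\tag{3}$$
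Moreover, every closed real interval $I\subseteq H_0$ satisfies
$$W(I)\le\max\{1,\ |I|+\lambda L^\varepsilon|I|^{1-\varepsilon}\}.\tag{4}$$

We say that $I$ is *$\delta$-heavy* if $W(I)\ge(1-\delta\lambda)(1+\lambda)|I|$. Below, $\kappa=1/1000$, and $\gamma$ is a small parameter with $\varepsilon\le\gamma\le\kappa$. Reflection preserves types and stability, so every statement has a mirror image.

**Definition 11.** A *frame* is a pair $(H,\omega)$, where $H\subseteq H_0$ is an integer interval, $|H|\ge L/100$ and $\omega\ge(1-\gamma\lambda)(1+\lambda)|H|$.

The *level-$j$ coordinate* of $x\in H$ is $((x-\min H)/|H|)^{2^j}$. A *level-$j$ interval* is an integer interval $I\subseteq H$, drawn in these coordinates. It is *initial* if it contains $\min H$. Two level-$j$ intervals define a *rectangle* $I\times I'$ and a *region* $\{(X,Y)\in I\times I':Y\le X\}$.

We write $|\cdot|_j$ for length or area in these coordinates. With $\nu_j=2^{2^j-1}\omega^{-2^j}$, the *weights* of an interval and of a planar set are
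$$w_j(I)=\nu_jW(\{x\in T_j(H):x_1\in I\}),\qquad w_j(Z)=\nu_j^2\,W(\{(x,y)\in T_j(H)^2:(x_1,y_1)\in Z\}).$$

If $W$ were the volume and $\omega=|H|$, weights would equal measures. Let $Z_I$ be the trapezoid $\{X\in I,\ 0\le Y\le X\}$. The definitions give
$$w_j(I\times I')\le w_j(I)w_j(I'),\qquad w_{j+1}(I)=2w_j(Z_I),\qquad|I|_{j+1}=2|Z_I|_j.\tag{5}$$
Comparing the roots of two copies of $T_j(H)$ produces $T_{j+1}(H)$, whatever the answer. Hence, by (2),
$$w_{j+1}(H)\ge2^{-1/N}w_j(H)^2\qquad\text{if }2^j\le N.\tag{6}$$

**Definition 12.** A set $E$ of level $j$ is *$(\alpha,\beta)$-tame* if $|E|_j\ge s(1-\alpha-\beta s^{-\kappa})$ whenever $0<s\le w_j(E)$.

It suffices to check this for $s=w_j(E)$, since the positive part of the right-hand side is non-decreasing in $s$. If $\alpha+\beta\le1/2$, an $(\alpha,\beta)$-tame set has weight at most $2$, and is therefore $(0,2\alpha+\beta)$-tame.

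**Lemma 13.** *In every frame, level-$0$ intervals are $(0,O(\gamma\lambda))$-tame.*

*Proof.* Let $s=w_0(I)\le200$. We may assume that $|I|_0<s$. If $W(I)\le1$, then $s\le200/L$, and (3) gives $2\gamma\lambda s^{-\kappa}\ge1$, so there is nothing to prove. Otherwise, (4) gives
$$(1-\gamma\lambda)(1+\lambda)s\le|I|_0+\lambda s(100/s)^\varepsilon\le|I|_0+\lambda s\big(1+(\varepsilon/\kappa)(100/s)^\kappa\big).$$
The claim follows because $1=O(s^{-\kappa})$. ∎

**Lemma 14.** *Let $0\le\alpha'\le\alpha$ and $2\alpha+\beta\le1/5$. Assume that level-$j$ intervals are $(\alpha,\beta)$-tame, and that initial ones are $(\alpha',\beta)$-tame. Then level-$j$ regions are $(2\alpha+\beta,\,1.5\beta)$-tame, and level-$(j+1)$ intervals are $(\frac74\alpha+\frac14\alpha'+\beta,\,1.5\beta)$-tame.*

*Proof.* Set $\hat\alpha=2\alpha+\beta$ and $\hat\beta=2^\kappa\beta$. For $0<s_1,s_2\le2$, we have $s_1^{-\kappa}+s_2^{-\kappa}\le1+2^\kappa(s_1s_2)^{-\kappa}$. By (5), rectangles are therefore $(\hat\alpha,\hat\beta)$-tame. Those whose second side is initial are $(\alpha+\alpha'+\beta,\hat\beta)$-tame.

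Consider a region $Z$, defined by $I$ and $I'$, whose weight $s$ satisfies
$$|Z|_j<s\qquad\text{and}\qquad1.4\,\hat\beta s^{-\kappa}\le1.\tag{7}$$
We may assume that $\min I\ge\min I'$. Split $Z$ along $X$ into $512$ strips, and split each strip along $Y$ into two parts. All $1024$ pieces have weight at least $s'=s/1024$. We claim that at least $256$ of the lower pieces are rectangles.

Since $1024^\kappa<1.007$, every rectangle of weight at least $s'$ has area at least $s'(0.8-1.007/1.4)\ge s'/25$. If the lower piece of the strip over $[a,b]$ is not a rectangle, the cut is higher than $a$. The upper piece then lies in $[a,b]^2$, so $b-a\ge\sqrt{s'/25}$. All these strips, except possibly one, lie over $I\cap I'$. That interval has length at most $\sqrt{2s}$, because $Z$ contains half of its square. There are thus at most $1+\sqrt{51200}<256$ such strips, which proves the claim.

There are finitely many regions. Let $\beta^*\ge0$ be least such that all of them are $(\hat\alpha,\beta^*)$-tame. If $\beta^*>1.4\hat\beta$, a region for which equality holds satisfies (7). Adding the areas of its pieces gives $\beta^*\le1.007(\hat\beta+3\beta^*)/4$, whence $\beta^*\le1.03\hat\beta$, a contradiction. Thus, regions are $(\hat\alpha,1.4\hat\beta)$-tame.

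Finally, we show that every trapezoid $Z_I$ is $(\frac74\alpha+\frac14\alpha'+\beta,\,1.4\hat\beta)$-tame. This is trivial if (7) fails. Otherwise, a quarter of its pieces are rectangles whose second side is initial. We add the areas again, using $1.007(1+3\cdot1.4)/4<1.4$. Passing to level $j+1$ by (5) multiplies the second parameter by $2^\kappa$, and $1.4\cdot4^\kappa<1.5$. ∎

### 4.3 Spreading heavy intervals

**Proposition 15.** *For every $\delta>0$, there is a $\gamma\in(0,\delta]$ such that the following holds if $\varepsilon\le\gamma$. Let $[u,v]\subseteq H_0$ be $\gamma$-heavy and of length at least $L/16$. Then $[u,u+x]$ is $\delta$-heavy for all $x\in(0,(v-u)/10]$ outside a set of measure at most $\delta L$. The same holds for the intervals $[v-x,v]$.*

We prove this by dismantling a large binomial tree and following a random branch, which gathers randomness at every scale between $\lambda$ and $1$.

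Let $Q$ be large in terms of $\delta$, let $\gamma$ be small in terms of $Q$, and set $J=\lceil\log(Q/\lambda)\rceil$. Then $2^J\gamma\lambda\le2Q\gamma$ is small, and (3) gives $2^J/N\le\gamma\lambda$. Let $H=[\lceil u\rceil,\lfloor v\rfloor]$. This interval is $\gamma$-heavy, and its length is at least $L/20$.

We first find a frame in which the errors at level $j$ grow more slowly than $2^j$.

**Lemma 16.** *There is a frame $(H^*,\omega)$, with $H^*$ a prefix of $H$ of length at least $|H|/2$, such that $w_J(H^*)\ge1-\gamma\lambda$ and all intervals and regions of level $j\le J$ are $(0,O(1.75^j\gamma\lambda))$-tame.*

*Proof.* In any frame, apply Lemma 13, and then Lemma 14 repeatedly with $\alpha'=\alpha$. For some $\beta=O(\gamma\lambda)$ and all $j\le J$, we find that
$$\text{level-}j\text{ intervals are }\big(2(2^j-1.5^j)\beta,\ 1.5^j\beta\big)\text{-tame}.\tag{8}$$
Set $\phi_j(I)=(2^{2^j-1}W(T_j(I)))^{2^{-j}}$, so that $w_j(I)=(\phi_j(I)/\omega)^{2^j}$ for initial intervals. Call an integer prefix $I$ of $H$ *long* if $|I|\ge|H|/4$. For such a prefix, (8) in the frame $(I,(1+\lambda)|I|)$ gives
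$$\phi_j(I)\le(1+O(\gamma\lambda))(1+\lambda)|I|.$$

Let $\theta=C\gamma\lambda$, for a large absolute constant $C$. Choose $j^*\le J$ and a long prefix $H^*$ that maximise $\phi_j(I)^{1+\theta}/|I|$. Set $\omega=\phi_{j^*}(H^*)$ and $\psi=\omega/((1+\lambda)|H^*|)$. Comparison with the pair $(0,H)$ gives
$$\psi^{1+\theta}\ge(1-\gamma\lambda)^{1+\theta}\,(|H|/|H^*|)^\theta.$$
Hence $\psi\ge1-\gamma\lambda$, and $(H^*,\omega)$ is a frame. Since $\psi\le1+O(\gamma\lambda)$, we also get $|H^*|\ge|H|/2$ when $C$ is large. In this frame $w_{j^*}(H^*)=1$, so (6) gives $w_J(H^*)\ge2^{-2^J/N}\ge1-\gamma\lambda$.

Let $I$ be an initial interval and $s=w_j(I)$. If $I$ is long, maximality gives
$$|I|_j\ge s^{1+\theta}\ge s\big(1-(\theta/\kappa)s^{-\kappa}\big).$$
Otherwise, $I$ lies in a long prefix of length at most $0.51|H^*|$, so that $s\le0.6^{2^j}$. Then $2^j=O(s^{-\kappa})$, and we use (8). In both cases, $I$ is $(0,1.5^j\beta')$-tame, where $\beta'=O(\gamma\lambda)$ and $\beta'\ge\beta$.

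We now iterate Lemma 14 with $\alpha'=0$. Level-$j$ intervals are $(4(1.75^j-1.5^j)\beta',\ 1.5^j\beta')$-tame, and the claim follows for both intervals and regions. ∎

We work in this frame until the end of Section 4.3. Set $q_j=Q(j+1)^2$, and let $k_j$ be the power of two in $[q_j^3,2q_j^3)$. The symbol $\eta_j$ denotes a deterministic bound of the form $q_j^{O(1)}1.75^j\gamma\lambda$, whose absolute exponent may change between occurrences. Since $\lambda\le2Q\,2^{-J}$,
$$\sum_{j\le J}\eta_j\le Q^{O(1)}\gamma\qquad\text{and}\qquad\sum_{j\le J}2^{-j}\eta_j\le Q^{O(1)}\gamma\lambda.\tag{9}$$
In particular, we may assume that $\eta_j\le q_j^{-5}$. By Lemma 16, a level-$j$ interval or region $E$ whose measure or weight is at least $q_j^{-O(1)}$ satisfies
$$|E|_j\ge(1-\eta_j)\,w_j(E).\tag{10}$$
The *deficit* of an interval is $d_j(I)=\max\{0,\ln(|I|_j/w_j(I))\}$.

Let $S$ be a uniform random subset of $\{1,\dots,J-1\}$, and let $U_0,\dots,U_J$ be uniform in $(0,1)$, all independent. Set $i_j=\lceil k_jU_j\rceil$. For $j<J$, let $j^+$ be the least element of $S\cup\{J\}$ above $j$. The level $j$ is *regular* if $2^{j^+-j}\le q_j$ and $1/q_j\le U_j\le1-1/q_j$. This fails with probability at most $4/q_j$.

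Split $H^*$, at level $J$, into $k_J$ parts, and let $I_J$ be the last one. By (10), every part has length at least $(1-\eta_J)/k_J$. Consequently, $|I_J|_J=(1\pm\eta_J)/k_J$ and $d_J(I_J)\le\eta_J$.

We define *ideal* real intervals, starting from $\tilde I_J=I_J$. For $j=J-1,\dots,1$, set $\tilde I_j=\tilde I_{j+1}$ if $j\notin S$. If $j\in S$, work in level-$j$ coordinates, and let $\tilde I_j$ be $[(i_j-1)/k_j,\ i_j/k_j]$ multiplied by the midpoint of $\tilde I_{j+1}$. Let $\tilde m$ be the midpoint of $\tilde I_1$ in level-$0$ coordinates.

**Lemma 17.** *With probability $1-O(1/Q)$, there is an initial level-$0$ interval $I_0=[0,t]$ such that $t\ge1/(100Q)$, $d_0(I_0)\le\lambda/Q$ and $|\ln(2t/\tilde m)|\le\lambda/Q$.*

*Proof.* We construct $I_{J-1},\dots,I_0$. For $j\ge1$, we maintain two properties in level-$j$ coordinates, both of which hold for $I_J$:

- The left endpoint of $I_j$ is at least $(8q_j)^{-2}$.
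- If $j\in S\cup\{J\}$, the ratio of the endpoints of $I_j$ lies between $1-5/q_j^2$ and $1-1/(2k_j)$.

*One step.* At level $j$, let $d=d_{j+1}(I_{j+1})$. We abort if $j$ is not regular or if $d>q_j^{-5}$. Otherwise, write $I_{j+1}=[a,b]$ in level-$j$ coordinates, and set $m=(a+b)/2$. We have $I_{j+1}=I_{j^+}$, and regularity gives $q_{j^+}\le q_j^3$. Our two properties therefore imply
$$a\ge1/(32q_j)\qquad\text{and}\qquad1-5/q_j^2\le a/b\le1-q_j^{-O(1)}.$$
In particular, the trapezoid $Z=Z_{I_{j+1}}$ has area at least $q_j^{-O(1)}$. By (5), its weight is at least $e^{-d}|Z|_j$.

Let $(k,i)=(k_j,i_j)$ if $j\ge1$, and $(k,i)=(2,1)$ if $j=0$. Split $Z$ along $Y$ into parts $Z_1,\dots,Z_k$, at heights $0=Y_0\le\dots\le Y_k$. The numbers $v_\ell=k|Z_\ell|_j/|Z|_j$ have mean $1$. By (10), they are at least $1-\chi_j$, where $\chi_j=d+\eta_j\le2q_j^{-5}$. Hence, the fraction of the area of $Z$ below $Y_\ell$ is $\ell/k\pm\chi_j$. The fraction below a height $y\le a$ is $y/m$, so
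$$Y_\ell=m(\ell/k\pm\chi_j)\le a\qquad\text{whenever }\ell/k\le1-1/(2q_j).\tag{11}$$

Thus $Z_i$ is a rectangle $I_{j+1}\times I'$, where $I'=[Y_{i-1},Y_i]$. We set $I_j=I'$ if $j\in S\cup\{0\}$, and $I_j=I_{j+1}$ otherwise. For $j\ge1$, (11) gives $Y_{i-1}\ge m/(2q_j)$ and $Y_i-Y_{i-1}=m(1/k\pm2\chi_j)$, which preserves both properties. For $j=0$, it gives $t=m(1/2\pm\chi_0)\ge1/(100Q)$.

*Deficits.* By (5), $w_j(I_{j+1})w_j(I')\ge e^{-d}|Z|_j/k$. Applying (10) to both intervals, we obtain
$$d_j(I_{j+1})+d_j(I')\le d+v_i-1+\eta_j.$$
The right-hand side is non-negative for every value of $i$, and its mean over $i$ is $d+\eta_j$. Let $\bar d_j$ be the expectation of $d_j(I_j)$, counted as $0$ if $I_j$ is not constructed. For $j\ge1$, each of the two intervals is chosen with probability $1/2$, so $\bar d_j\le\bar d_{j+1}/2+\eta_j$. Since $1.75<2$, summing this recurrence gives $\bar d_j\le\eta_j$. At level $0$ we have $v_1\le1+\chi_0$, so $\bar d_0\le\eta_0$ too. By Markov's inequality and (9), we abort with probability $O(1/Q)$.

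*Positions.* The level-$0$ coordinate of a level-$j$ midpoint is a power mean of the level-$0$ endpoints. If the logarithms of these endpoints change by at most $\Delta$, so does the logarithm of their power mean. By (11), step $j$ therefore adds at most $4q_j2^{-j}\chi_j$ to the logarithmic distance between actual and ideal endpoints, measured at level $0$. Hence, unless we abort,
$$|\ln(2t/\tilde m)|\le\sum_{j<J}4q_j2^{-j}\chi_j.$$
Counted as $0$ when we abort, both this sum and $d_0(I_0)$ have expectation at most $Q^{O(1)}\gamma\lambda$, by (9). Markov's inequality completes the proof. ∎

Set $E_j=-2^{-j}\ln U_j$, an exponential variable of rate $2^j$, and let $\Sigma=E_J+\sum_{j\in S}E_j$.

**Lemma 18.** *There is a random variable $\Sigma'$ whose law is within total variation distance $O(1/Q)$ of that of $\Sigma$, and such that $|\ln\tilde m+\Sigma'|\le\lambda\ln(Q)/Q$ with probability at least $1-1/Q$.*

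*Proof.* Power means are homogeneous, so we can write $-\ln\tilde m=\xi_J+\sum_{j\in S}\xi_j$, where $0\le\xi_J\le2^{-J}$. For $j\in S$, the number $e^{-\xi_j}$ is a power mean of $((i_j-1)/k_j)^{2^{-j}}$ and $(i_j/k_j)^{2^{-j}}$, whose exponent depends on $S$ only. Thus $\xi_j$ is a function of $S$ and $U_j$. If $j$ is regular, then $|\xi_j-E_j|\le2^{1-j}q_j/k_j$.

Set $\Sigma'=E_J+\sum_{j\in S}\xi_j$. The second claim holds whenever $U_J\ge1/Q$.

For the first claim, replace $\xi_j$ by $E_j$, in increasing order of $j$. When we treat $j\in S$, the sum contains the term $E_{j^+}$. Condition on $S$ and on all the variables $U_i$ with $i\ne j^+$. The replacement then shifts an exponential variable of rate $2^{j^+}$ by a constant. This changes its law by at most $2^{j^+}|\xi_j-E_j|$, which is at most $2/q_j$ if $j$ is regular. The total distance is at most $\sum_j6/q_j=O(1/Q)$. ∎

*Proof of Proposition 15.* Set $\zeta=\lambda/\sqrt Q$ and $t'=e^{\zeta-\Sigma'}/2$. For $x>0$, let $F(x)=[u,\lceil u\rceil+x|H^*|]$. By Lemmas 17 and 18, with probability $1-O(1/Q)$, we have $t\le t'\le e^{2\zeta}t$ and
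$$W(F(t'))\ge\omega te^{-\zeta}\ge(1-\gamma\lambda)(1+\lambda)e^{-3\zeta}\,t'|H^*|.$$
By (3), we also have $|F(t')|\le(1+\zeta)t'|H^*|$. Hence $F(t')$ is $(5/\sqrt Q)$-heavy, and thus $\delta$-heavy.

The variable $R=E_J+\sum_{j\in S,\,j\ge2}E_j$ has mean at most $1/2$. Therefore, with probability at least $1/8$, we have both $R\le\ln2$ and $1\in S$. On this event, and given $R$, the variable $e^{-\Sigma}/2=e^{-R}\sqrt{U_1}/2$ has density at least $8x$ at each $x\in(0,1/4)$. It follows that $e^{\zeta-\Sigma}/2$ has density at least $x/2$ there.

Let $B$ be the set of those $x\in(0,1/4)$ for which $F(x)$ is not $\delta$-heavy. Since $t'\in B$ with probability $O(1/Q)$, Lemma 18 gives $\int_Bx\,dx=O(1/Q)$. Thus $B$ has measure $O(Q^{-1/2})$. Since $|H^*|/4\ge(v-u)/10$ and $\lceil u\rceil-u<1\le\gamma^2L$, the first statement follows when $Q$ is large. The second is its mirror image. ∎

### 4.4 Comparing two heavy intervals

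*Proof of Proposition 10.* Let $\delta$ be a small absolute constant, and measure positions from $\min H_0$. We apply Proposition 15 twice: first to $H_0$, and then, in its mirror form, to the heavy prefixes it provides. The first application uses, as its $\delta$, the $\gamma$ required by the second. If $\varepsilon$ is small enough, $[v-x,v]$ is thus $\delta$-heavy for all
$$(v,x)\in[L/16,L/10]\times(0,L/160]$$
outside a set of area at most $\delta L^2$.

Choose an integer $g$ such that $L/2000<2^g\le L/1000$, and set $R=(1-\lambda/10)2^g$. For $z\in[0.07L,0.09L]$ and $y\in[1/2,1]$, consider the intervals $I$ and $I'$ with centre $z$ and lengths
$$a=(2+y)R,\qquad b=(2+2/y)R.$$
These lengths are chosen so that
$$a+b-\sqrt{a^2+b^2}=2R.\tag{12}$$
The maps that send $(z,y)$ to $(z+a/2,a)$ and to $(z+b/2,b)$ are injective, take values in the above rectangle, and have Jacobian at least $R$ in absolute value. The pairs $(z,y)$ for which $I$ or $I'$ is not $\delta$-heavy thus have area $O(\delta L)$, out of $L/100$. We can therefore fix a pair for which both are $\delta$-heavy.

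Round both intervals inwards to integer intervals. This keeps their values and, by (3), moves their endpoints by $O(\delta\lambda L)$. Compare an unknown $X\in I$ with an unknown $Y\in I'$. One answer keeps half of $W(I\times I')$, and up to reflection it is $Y\le X$. Up to rounding, it leaves a trapezoid $Z$ whose vertical sides have lengths $(b-a)/2$ and $(b+a)/2$. By (2),
$$W(Z)\ge(1-O(\delta\lambda))(1+\lambda)^2\operatorname{area}(Z).$$

Split $Z$ into two parts along $X$, and split the right part into two along $Y$. By Lemmas 13 and 14, level-$0$ regions of the frame $(H_0,(1+\lambda)L)$ are $(0,O(\delta\lambda))$-tame. All our pieces have weight bounded below by a constant. Hence, both cuts halve the area up to a relative error $O(\delta\lambda)$.

The vertical cut that halves the area exactly has length $\ell=\frac12\sqrt{a^2+b^2}$. By (12), the right part thus has width $R\pm O(\delta\lambda L)$. The second cut lies at height $(2\ell+a+b)/8\pm O(\delta\lambda L)\le0.7\ell$ above the base. The lower piece is therefore a rectangle $I_1\times I_2$, with sides of length $\Theta(L)$, such that
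$$W(I_1)W(I_2)\ge(1-O(\delta\lambda))(1+\lambda)^2|I_1||I_2|.$$

By (4), $W(I_2)\le(1+O(\delta\lambda))(1+\lambda)|I_2|$. If $\delta$ is small enough, it follows that
$$W(I_1)\ge(1-O(\delta\lambda))(1+\lambda)(1-\lambda/10)\,2^g>2^g.$$
However, $|I_1|\le R+O(\delta\lambda L)<2^g$, so binary search gives $W(I_1)\le2^g$. This contradiction proves Proposition 10, and thereby Theorems 4, 1, 2 and 3. ∎
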